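\documentclass[11pt,oneside]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ques}[thm]{Question}
\newtheorem{fact}[thm]{Fact}

\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\supp}{supp}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\Fp}{\mathbb{F}_p}

\title{Group laws, residual finiteness, and intermediate growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that no residually finite group of intermediate growth satisfies a law. More precisely, a finitely generated residually finite group satisfying a law is either virtually nilpotent or has an elementary amenable quotient of exponential growth.

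Consequently, a law holds in some group of intermediate growth if and only if it holds in a simple one. The proof rests on a study of weak identities of graded algebras, and on the fact, also proved here, that every non-zero complex Lie algebra satisfying a group law has a non-zero locally nilpotent ideal.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Gamma$ be a finitely generated group. A \emph{law} of $\Gamma$ is a non-trivial element $w$ of a free group $F_d$ such that $w(g_1,\dots,g_d)=1$ for all $g_i\in\Gamma$. By Gromov's theorem \cite{Gro}, $\Gamma$ has polynomial growth exactly when it is virtually nilpotent. Groups of \emph{intermediate} growth, neither polynomial nor exponential, were discovered by Grigorchuk \cite{Gri}.

For semigroups, laws place almost no constraint on growth. Greenfeld, Leemann, Moreira and Zelmanov \cite{GLMZ} showed that for every non-decreasing submultiplicative function $f$, some semigroup satisfying $X^3=0$ has growth equivalent to $n^2f(n)$. Their semigroups are monomial, hence residually finite. They end by pointing out that the situation for groups is unknown (see \cite{CM} for related problems):

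\begin{ques}\label{ques}
Can a group of intermediate growth satisfy a law?
\end{ques}

Negative answers are known for special laws. Solvable groups were treated by Milnor and Wolf \cite{Mil,Wolf}. A finitely generated residually finite group is virtually nilpotent if it satisfies a law $x^n$ (Zelmanov \cite{Z1}), an Engel law (Wilson \cite{Wil}), or a semigroup law (see \cite{Sha,BMM}). For arbitrary laws, Wilson and Zelmanov \cite{WZ} obtained a polynomial identity in the associated Lie algebra, and Zelmanov \cite{Z2} proved that finitely generated residually-$p$ \emph{torsion} groups with a law are finite. Ab\'ert \cite{Ab} showed that weakly branch groups, such as Grigorchuk's, have no laws.

Our main result settles Question \ref{ques} for residually finite groups and all laws.

\begin{thm}\label{thm:main}
Let $\Gamma$ be a finitely generated residually finite group satisfying a law. Then either $\Gamma$ is virtually nilpotent, or it has an elementary amenable quotient of exponential growth. In the second case, $\Gamma$ contains a free subsemigroup of rank two and has uniform exponential growth.
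\end{thm}

We do not answer Question \ref{ques} for all groups, but we reduce it to simple groups. A group is \emph{locally graded} if each of its non-trivial finitely generated subgroups has a non-trivial finite quotient.

\begin{cor}\label{cor:simple}
No locally graded group of intermediate growth satisfies a law. If a law holds in some group of intermediate growth, then it holds in a simple group of intermediate growth.
\end{cor}

The core of Theorem \ref{thm:main} is the following statement.

\begin{thm}\label{thm:prop}
Let $G$ be a finitely generated pro-$p$ group satisfying a law. If all solvable quotients of $G$ are virtually nilpotent, then so is $G$.
\end{thm}

The earlier results on residually finite groups use the torsion, or the form of the law, to produce ad-nilpotent elements in a Lie algebra. Neither is available here. The hardest case is that of a group with torsion-free nilpotent quotients of unbounded dimension, and it is handled by a theorem on Lie algebras. A Lie algebra of characteristic zero \emph{satisfies the group law} $w$ if all homogeneous components of $\log w(e^{X_1},\dots,e^{X_d})$ vanish on it.

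\begin{thm}\label{thm:lie}
In a non-zero complex Lie algebra satisfying a group law, the ad-nilpotent elements form a non-zero locally nilpotent ideal.
\end{thm}

Several classical devices are used below: Fox derivatives \cite{Fox}, Magnus rewriting, Lazard elimination, Martindale's way of producing centroid elements \cite{Mar}, and the elimination of automorphisms from an identity, as in Kharchenko's theory \cite{Kha}. Lemma \ref{lem:tail} follows Ab\'ert's idea \cite{Ab} of perturbing a word independently along its path. The classification of finite simple groups enters only through Fact \ref{fact}(4), which is not needed when $\Gamma$ is virtually residually nilpotent.

\section{Preliminaries on laws and identities}

The \emph{Fox derivatives} of an element $h$ of the group ring of $F_d$ are defined by $h-h(1,\dots,1)=\sum_i\partial_ih\cdot(x_i-1)$. If $V$ is an abelian normal subgroup of a group $G$, then for every word $u$,
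\begin{equation}\label{eq:fox}
u(a_1,\dots,za_i,\dots,a_d)=\big(\partial_iu(a)\cdot z\big)\,u(a)\qquad(z\in V,\ a\in G^d).
\end{equation}
If $u$ is reduced and involves $x_i$, then $\partial_iu$ is a non-empty signed sum of distinct prefixes of $u$.

We use the following known results.

\begin{fact}\label{fact}
\begin{enumerate}
\item A linear group over a field which satisfies a law is virtually solvable \cite{Pla}.
\item A finitely generated algebra of Gelfand--Kirillov dimension one is PI \cite{SSW}. A prime PI algebra embeds in a matrix algebra over an extension field \cite{Pos}.
\item Let $G$ be a finitely generated pro-$p$ group, $\Delta$ the augmentation ideal of $\Fp[[G]]$, and $G_{[n]}=G\cap(1+\Delta^n)$. The restricted Lie algebra $\bigoplus G_{[n]}/G_{[n+1]}$ is generated in degree one. If one of its components is zero, then $G$ has finite rank and is linear over $\ZZ_p$ \cite[Chapters 7, 11, 12]{DDMS}.
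\item A given law holds in only finitely many non-abelian finite simple groups \cite{Jon}. It bounds the non-solvable length of the finite groups satisfying it \cite[Theorem A]{FLP}, and the Fitting height of the solvable ones \cite[Theorem A]{LP}.
\item A finitely generated elementary amenable group which is not virtually nilpotent contains a free subsemigroup of rank two \cite{Chou} and has uniform exponential growth \cite{Osin}.
\item In a finitely generated group without free subsemigroups of rank two, all terms of the derived series are finitely generated \cite{LMR}.
\item If $N\lhd G$, and both $N$ and $G/N'$ are nilpotent, then $G$ is nilpotent \cite{Hall}.
\end{enumerate}
\end{fact}

\noindent\emph{Conventions.} In profinite or pro-nilpotent objects, subgroups, ideals and submodules are closed, and generation is topological, unless stated otherwise. We write $G^{(s)}$ and $\gamma_s(G)$ for the derived and lower central series.

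An infinite (or infinite-dimensional) object is \emph{just infinite} if its proper quotients are finite (or finite-dimensional); for graded algebras only graded quotients are considered. \emph{Just non-solvable} is defined likewise. Whenever we pass to such a quotient, Zorn's lemma applies for the usual reason. If the closed union $U$ of a chain had a finite, finite-dimensional or solvable quotient, then $U$ would be finitely generated, and by the Frattini or Nakayama argument it would equal a member of the chain.

\section{Graded algebras with a weak identity}

In this section $A=\bigoplus_{n\geq0}A_n$ is an associative algebra over an arbitrary field $k=A_0$, generated by the finite-dimensional space $A_1$, and $L\subseteq A$ is the Lie algebra generated by $A_1$. We assume that $A$ has a \emph{weak identity}, that is, a non-zero multilinear associative polynomial vanishing on $L$. These hypotheses pass to graded quotients.

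We write $h_V$ for the Hilbert series of a graded space $V$. If $A$ is infinite-dimensional and $\rho\in(0,1]$ is the radius of convergence of $h_A$, then $\dim A_n\geq\rho^{-n}$ by Fekete's Lemma. Thus $h_A(t)\to\infty$ as $t\uparrow\rho$.

After renaming variables, a weak identity of degree $n$ takes the form
$$\varphi=\psi(y_1,\dots,y_{n-1})\,y_n+(\text{monomials not ending in }y_n),\qquad\psi\neq0.$$
Let $I$ be the left ideal generated by the values of $\psi$ on $L$, and let $S$ be a graded complement of $I$ in $A$. If $n$ is minimal, then $I\neq0$.

\begin{lem}\label{lem:absorb}
The ideal $I$ is two-sided. For every tuple $\mathbf z\in L^m$ we have $A\mathbf zA=S\mathbf zA$ in the bimodule $A^m$.
\end{lem}

\begin{proof}
For $x\in L$, the commutator $[x,\psi(y_1,\dots,y_{n-1})]$ is a sum of values of $\psi$. Hence $IL\subseteq I$, and $I$ is two-sided. Apply $\varphi$ with $y_n$ equal to each coordinate of $\mathbf z$. This shows that for homogeneous $a\in I$, the tuple $a\mathbf z$ is a sum of terms $a'\mathbf zb$ with $\deg a'<\deg a$. Now use induction on the degree.
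\end{proof}

\begin{lem}\label{lem:subexp}
The algebra $A$ has subexponential growth.
\end{lem}

\begin{proof}
Suppose that $\rho<1$. Factor out a graded ideal which is maximal subject to preserving $\dim A_n\geq\rho^{-n}$ for all $n$. By submultiplicativity, the Hilbert series of every proper graded quotient now converges at $\rho$. With $\varphi$ of minimal degree, we get $h_S(\rho)<\infty$.

Since $A$ does not grow polynomially, $L$ is infinite-dimensional. Choose a homogeneous $0\neq z\in L$ with $\rho^{\deg z}h_S(\rho)\leq\frac12$. Lemma \ref{lem:absorb} gives
$$h_A(t)\leq h_{A/AzA}(\rho)+\tfrac12h_A(t)\qquad(0<t<\rho).$$
So $h_A$ stays bounded, a contradiction.
\end{proof}

\begin{prop}\label{prop:ji}
If $A$ is just infinite, then it embeds in a matrix algebra over an extension field of $k$.
\end{prop}

\begin{proof}
We claim that for some $m$ there is a non-zero bimodule map $c\colon A_{\geq m}\to A$ which is homogeneous of degree $e\neq0$. If $\dim L<\infty$, multiply by an element of the top component of $L$, which is central in $A$.

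Suppose that $\dim L=\infty$ and that there is no such map. Take $\varphi$ of minimal degree, so that $r=\dim S$ is finite. Choose non-zero homogeneous $z_0,\dots,z_r\in L$ of distinct degrees $d_j$, and put $N_j=A(z_0,\dots,z_j)A\subseteq A^{j+1}$.

We show by induction that $N_j$ has finite codimension. This is clear for $j=0$. The kernel of the projection $N_j\to N_{j-1}$ is a graded ideal of $A$, so it suffices to see that it is non-zero. Otherwise $N_j$ is the graph of a bimodule map $N_{j-1}\to A$ with image $Az_jA$. Now $N_{j-1}\supseteq(A_{\geq m})^{\oplus j}$ for some $m$. On the summand indexed by $i<j$ the map has degree $d_j-d_i\neq0$, so it vanishes there. Hence $Az_jA$ is finite-dimensional, which is absurd.

Give $(z_0,\dots,z_r)$ degree zero. By Lemma \ref{lem:absorb}, as $t\uparrow\rho$,
$$r\,h_A(t)\geq h_{N_r}(t)\geq\sum_jt^{-d_j}h_A(t)-O(1)\geq(r+1)h_A(t)-O(1).$$
This contradiction proves the claim.

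The image of $c$ has finite codimension, so its kernel is zero. Therefore $\dim A_n=\dim A_{n+e}$ for large $n$, and $A$ has Gelfand--Kirillov dimension one. A product of non-zero graded ideals contains $A_n$ for large $n$, so $A$ is prime. Apply Fact \ref{fact}(2).
\end{proof}

\begin{rem}
Theorem \ref{thm:main} contains the restricted Burnside theorem, which we never invoke. Its place is taken by the argument above, and by the profinite version in Proposition \ref{prop:fab}. Indeed, Proposition \ref{prop:ji} and the Engel--Jacobson theorem recover Zelmanov's theorem \cite{Z2} that a finitely generated PI Lie algebra is nilpotent if all commutators in its generators are ad-nilpotent.
\end{rem}

\begin{lem}\label{lem:density}
Suppose that $A_1=X\oplus Y$ and that $A$ is also graded by the degree in $Y$. Suppose that for each $\ell$, the elements
$$z=[x_1,[x_2,\dots,[x_j,y]\dots]]\qquad(0\leq j<\ell,\ x_i\in X,\ y\in Y)$$
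generate a finite-dimensional algebra $B_\ell$. Then the $Y$-degrees occurring in $A_q$ are $o(q)$.
\end{lem}

\begin{proof}
We use induction on $\deg\varphi$. If it is $1$, then $A=k$. Otherwise the lemma holds for $A/I$, which has the weak identity $\psi$. Choose $S$ bigraded. Given $\varepsilon>0$, there is $C$ such that $\deg_Ys\leq\varepsilon\deg s+C$ for all bihomogeneous $s\in S$. Fix $\ell\geq(C+1)/\varepsilon$.

Moving the letters from $X$ to the right, we see that $A$ is spanned by products of elements $z$, followed by a word in $X$. By Lemma \ref{lem:absorb},
$$A=B_\ell\,k\langle X\rangle+\sum_{\deg z>\ell}SzA.$$
In the last sum, $\deg_Y(sz)\leq\varepsilon\deg s+C+1\leq\varepsilon\deg(sz)$. By induction on $q$, the $Y$-degrees in $A_q$ are at most $\varepsilon q+C'$, where $C'$ bounds the degrees in $B_\ell$.
\end{proof}

\section{Lie algebras satisfying a group law}

Lie algebras in this section are over $\CC$. The full linearizations of the multihomogeneous components of $\log w(e^{X_1},\dots,e^{X_d})$ are called the \emph{components} of $w$. They are not all zero, since the $e^{X_i}$ generate a free group, and $L$ satisfies $w$ exactly when they all vanish on $L$. An element $y$ is \emph{nil} if $\ad y$ is nilpotent, and $L$ is \emph{reduced} if it has no non-zero nil elements.

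\subsection{Nil elements}

\begin{lem}\label{lem:nil}
Let $L$ satisfy a group law $w$.
\begin{enumerate}
\item If $y_1,\dots,y_m$ are nil, then the $\ad y_i$ generate a nilpotent associative algebra.
\item The nil elements form an ideal. It is homogeneous for every grading of $L$ by an abelian group.
\end{enumerate}
\end{lem}

\begin{proof}
(1) A non-zero multilinear identity of $L$ can be written in the form $\varphi(\ad x_1,\dots,\ad x_n)x_0$. So the subalgebra of $\End(L)[t]$ generated by the $t\ad y_i$ has a weak identity. Suppose that it is infinite-dimensional. By Proposition \ref{prop:ji}, it has an infinite-dimensional graded quotient inside some $M_r(K)$, with $K\supseteq\CC$ algebraically closed.

The images of the generators generate a Lie $K$-algebra satisfying $w$. It does not contain $\mathfrak{sl}_2(\CC)$, since otherwise $w$ would be a law of $\mathrm{SL}_2(\CC)$ by analytic continuation. So it is solvable. By Lie's theorem, the generators, being nilpotent, are strictly upper triangular in a common basis. Then their long products vanish, a contradiction.

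(2) By (1), the nil elements form a subspace. If $y$ is nil and $z\in L$, then $y$ and $e^{t\ad z}y$ are nil in $L[[t]]$, which also satisfies $w$. Hence their difference $t[z,y]+\cdots$ is nil, and so is $[z,y]$. Finally, the ideal is stable under the automorphisms defined by characters of the grading group.
\end{proof}

\subsection{Gradings from derivations}

Let $D$ be a derivation of $L$. View a multilinear Lie polynomial $\Phi$ of degree $k$ as a map $L^{\otimes k}\to L$, and let $D_l$ denote $D$ acting on the $l$-th factor. Let $\supp_D\Phi\subseteq\CC^k$ be the set of common zeros of the polynomials $Q$ such that $\Phi\circ Q(D_1,\dots,D_k)=0$. Put $\TT=\mathbb R/\ZZ$.

\begin{prop}\label{prop:grading}
Let $L$ be reduced and satisfy a group law, and let $D$ be a non-nilpotent derivation. There is a graded Lie algebra $\widetilde L=\bigoplus_{\theta\in\TT}\widetilde L_\theta$ with the following properties.
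\begin{enumerate}
\item Let $C\subseteq\ZZ^k$ be finite, and let $\supp_D\Phi\subseteq\bigcup_{c\in C}\{\alpha:c\cdot\alpha=0\}$. Then $\Phi$ vanishes on $\widetilde L_{\theta_1}\otimes\dots\otimes\widetilde L_{\theta_k}$ whenever $c\cdot\theta\neq0$ for all $c\in C$.
\item $\widetilde L_\theta\neq0$ for some $\theta$ of infinite order.
\item For every homogeneous $u\neq0$ there is a homogeneous $v$ such that $(\ad u)^jv\neq0$ for all $j$.
\end{enumerate}
In particular, $\widetilde L$ satisfies the identities of $L$ (take $C=\emptyset$), and it is reduced by Lemma \ref{lem:nil}(2).
\end{prop}

\begin{proof}
\emph{Step 1: persistent polynomials.} Call a multihomogeneous Lie polynomial $a(z_1,z_2,\dots)$ \emph{persistent} if it does not vanish identically on any of the subspaces $D^NL$. Thus $z_1$ is persistent. We claim that if $a$ is persistent, then so is $(\ad a)^qz$, where $z$ is a new variable.

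Otherwise, for some $W=D^NL$ and every value $u$ of $a$ on $W$, the operator $(\ad u)^q$ kills $W$. Then $(\ad u)^{2q}$ kills $W+[W,W]$. In $\CC[X,Y]$, the monomial $X^{3N}$ lies in the ideal generated by $(X+Y)^N$ and $X^NY^N$. Hence $[D^{3N}L,L]\subseteq W+[W,W]$. If $u$ is a value of $a$ on $D^{3N}L$, then $[u,L]\subseteq[D^{3N}L,L]$. So $u$ is nil, and therefore zero. This contradicts persistence.

\emph{Step 2: graded models.} Fix a compact set $\Theta\subseteq\TT$ of measure at least $\frac12$, consisting of elements of infinite order. Let $a$ be persistent of degree $k$, with full linearization $\Psi$. No power of $D_1\cdots D_k$ kills $\Psi$. By the Nullstellensatz, some $\alpha\in\supp_D\Psi$ has all coordinates non-zero.

Let $\mathcal F$ be the Lie algebra of maps $L^k\to L$ generated by the $D^je_l$, where $e_1,\dots,e_k$ are the coordinate projections. It is multigraded, and its multilinear part $P$ is a finitely generated $\CC[D_1,\dots,D_k]$-module. The element $\Psi\in P$ survives localization at $\alpha$. By Krull's intersection theorem, $\Psi\notin\sum_lP\circ(D_l-\alpha_l)^N$ for some $N$. Let $M_a$ be the quotient of $\mathcal F$ by the $D$-stable ideal generated by the $(D-\alpha_l)^Ne_l$. Then $\Psi(e_1,\dots,e_k)\neq0$ in $M_a$.

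The algebra $M_a$ is graded by the generalized eigenspaces of $D$. Every relation $\Phi\circ Q=0$ of $L$ holds in $M_a$, so each $\Phi$ vanishes on tuples of weights outside $\supp_D\Phi$. For a Haar-random character $\tau\colon\CC\to\TT$ of the discrete group $\CC$, each $\tau(\alpha_l)$ is uniformly distributed. So we can choose $\tau$ with $\tau(\alpha_l)\in\Theta$ for at least $k/2$ indices $l$; call these indices good. Regraded through $\tau$, the algebra $M_a$ satisfies (1).

Each index $l$ comes from a variable $z_i$ of $a$. Let $y_i$ be the sum of $\lambda_le_l$ over the good indices coming from $z_i$, and let $x_i$ be the sum over the others; here $\lambda_l\in\CC$, and empty sums are zero. The coefficient of $\lambda_1\cdots\lambda_k$ in $a(x+ty)$ is $t^j\Psi(e_1,\dots,e_k)$ with $j\geq k/2$. So for suitable $\lambda_l$,
\begin{equation}\label{eq:heavy}
\deg_ta(x+ty)\geq\tfrac12\deg a.
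\end{equation}

\emph{Step 3: a reduced quotient.} Let $M=\prod_aM_a$, over all persistent $a$. For $U\subseteq\TT$ put $M(U)=\prod_a\bigoplus_{\theta\in U}(M_a)_\theta$. Step 2 gives $x_i\in M$ and $y_i\in M(\Theta)$ satisfying (\ref{eq:heavy}) for all persistent $a$ at once. By Zorn's lemma, there is an ideal $J$ maximal subject to this remaining true in $\overline M=M/J$.

We claim that $\overline M$ is reduced. If not, then by Lemma \ref{lem:nil}(2) and maximality, there is a persistent $a$ of degree $k$ such that $a(x+ty)=\sum t^ja_j$, with $a_j$ nil in $\overline M$ for all $j\geq k/2$. In $\End(\overline M)[s,s']$, let $X$ be spanned by the $s\ad a_j$ with $j<k/2$, and $Y$ by the $ss'\ad a_j$ with $j\geq k/2$. By Lemma \ref{lem:nil}, Lemma \ref{lem:density} applies to the algebra they generate. Thus a non-zero product of $q$ operators $\ad a_j$ has only $o(q)$ factors with $j\geq k/2$.

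It follows that $(\ad a)^qz$, evaluated at $x+ty$, has $t$-degree at most $\frac{k-1}2q+o(q)$. But this polynomial is persistent of degree $kq+1$, contradicting (\ref{eq:heavy}).

Write $\overline M(U)$ for the image of $M(U)$. Taking $a=z_1$ in (\ref{eq:heavy}) gives $\overline M(\Theta)\neq0$.

\emph{Step 4: passing to a limit.} Fix a non-principal ultrafilter on $\mathbb N$. Let $\widetilde L_\theta$ be the subspace of the ultrapower of $\overline M$ represented by sequences $u_n\in\overline M([\theta-\varepsilon_n,\theta+\varepsilon_n])$, where $\varepsilon_n\to0$ along the ultrafilter. The external direct sum $\widetilde L$ of these spaces is a $\TT$-graded Lie algebra. It satisfies (1), because the conditions $c\cdot\theta\neq0$ are open.

Note that $\overline M(U\cup U')=\overline M(U)+\overline M(U')$. So for each $n$, some arc of length $1/n$ centered in $\Theta$ carries a non-zero element. The limit of the centers gives (2). If $u=(u_n)\neq0$, then $(\ad u_n)^n\neq0$ for almost all $n$. Hence this operator is non-zero on some $v_n$ carried by an arc of length $1/n$, and $v=(v_n)$ gives (3).
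\end{proof}

\subsection{Shortening the law}

\begin{proof}[Proof of Theorem \ref{thm:lie}]
By Lemma \ref{lem:nil}, we must show that no non-zero reduced algebra $L$ satisfies a group law $w$. Take a counterexample with $w$ as short as possible, and with $x_1$ occurring in $w$. All exponent sums of $w$ are zero, since $L\neq0$. So $w=w'(x_{i,j})$, where $x_{i,j}=x_1^jx_ix_1^{-j}$ for $i\geq2$, and $w'$ is a non-trivial word shorter than $w$. We construct a non-zero reduced algebra satisfying $w'$.

Let $0\neq x\in L$ and $D=\ad x$. Substituting $e^{sx}$ for $x_1$, we find that $w'\big(\exp(te^{jsD}y_i)\big)=1$ as formal series in $s,t$, for all $y_i\in L$. Fix indices $i_1,\dots,i_k$ and linearize, placing the $l$-th new variable in $y_{i_l}$. This gives a finite sum
$$\sum_{e\in\ZZ^k}\Phi_e\circ\exp\Big(s\sum_le_lD_l\Big)=0,$$
where $\Phi_e$ is the component of $w'$ whose $l$-th variable comes from $x_{i_l,e_l}$. Apply $\frac{d}{ds}-\sum_le'_lD_l$ for each $e'\neq e$ occurring in the sum, and put $s=0$. We get $\Phi_e\circ\prod_{e'\neq e}\sum_l(e_l-e'_l)D_l=0$.

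Let $\widetilde L$ be given by Proposition \ref{prop:grading}. For each component $\Phi$ of $w'$ there is then a finite set $C\subseteq\ZZ^k\setminus\{0\}$ such that $\Phi$ vanishes on homogeneous elements of degrees $\theta_1,\dots,\theta_k$, unless $c\cdot\theta=0$ for some $c\in C$.

Now choose $0\neq y\in\widetilde L$, homogeneous of a degree of infinite order, and put $E=\ad y$. For every $\lambda\in\CC^\times$, a suitable character $\TT\to\CC^\times$ defines an automorphism $\sigma$ of $\widetilde L$ with $\sigma E=\lambda E\sigma$. Write $\sigma^e=\sigma^{e_1}\otimes\dots\otimes\sigma^{e_k}$. Then $\Phi\circ\prod_{c\in C}(\sigma^c-1)=0$. Expand this as a non-empty sum $\sum_ep_e\Phi\sigma^e=0$, where the $p_e\neq0$ do not depend on $\lambda$.

Since $E$ is a derivation, $E\,\Phi\sigma^e=\Phi\sigma^e\Delta_e$, where $\Delta_e=\sum_l\lambda^{-e_l}E_l$. Fix one exponent $e$, and apply the operators $\Xi\mapsto E\,\Xi-\Xi\Delta_{e'}$ for all the others. What remains is $\Phi\sigma^e\prod_{e'\neq e}(\Delta_e-\Delta_{e'})=0$, that is,
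$$\Phi\circ\prod_{e'\neq e}\ \sum_l\big(1-\lambda^{e_l-e'_l}\big)E_l=0.$$
Suppose that no non-empty subsum of the coordinates of $\alpha\in\CC^k$ is zero. Then each $\sum_l(1-\lambda^{e_l-e'_l})\alpha_l$ is a non-zero Laurent polynomial in $\lambda$, so $\alpha\notin\supp_E\Phi$.

Apply Proposition \ref{prop:grading} again, to $(\widetilde L,E)$, and call the result $\widehat L$. All components of $w'$ vanish on homogeneous elements of $\widehat L$ whose degrees have no zero subsum. By (2), there is an additive map $\phi\colon\TT\to\mathbb R$ such that
$$H=\bigoplus_{\phi(\theta)>0}\widehat L_\theta\neq0.$$
This subalgebra satisfies $w'$. If $0\neq u\in H$ is homogeneous and $v$ is as in (3), then $(\ad u)^jv\in H$ for large $j$. So $u$ is not nil in $H$. By Lemma \ref{lem:nil}(2), $H$ is reduced, contradicting the choice of $w$.
\end{proof}

\begin{cor}\label{cor:pronil}
Let $\mathfrak h$ be an inverse limit of finite-dimensional nilpotent Lie algebras. If $\mathfrak h$ satisfies a group law and every $\mathfrak h/\mathfrak h^{(j)}$ is finite-dimensional, then $\dim\mathfrak h<\infty$.
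\end{cor}

\begin{proof}
An open ideal contains some $\mathfrak h^{(j)}$, so it has finite-dimensional abelianization and is finitely generated. Thus, if the assertion fails, we may take $\mathfrak h$ just infinite. By Theorem \ref{thm:lie}, the closure of the set of nil elements is an open ideal. It is generated by finitely many nil elements, so it is nilpotent. Then $\mathfrak h$ is solvable, hence finite-dimensional.
\end{proof}

\section{Pro-$p$ groups satisfying a law}

Call a finitely generated pro-$p$ group $G$ \emph{admissible} if it satisfies a law and every $G/G^{(s)}$ is virtually nilpotent. A subgroup is \emph{large} if it contains some $G^{(s)}$. Its abelianization is then a section of $G/G^{(s+1)}$, so large subgroups are finitely generated. A \emph{tail} of $G$ is a quotient of a large subgroup. Tails are admissible, and a tail of a tail is a tail. A \emph{box} is a set $a_1K\times\dots\times a_dK$, where $K$ is large and normal.

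\subsection{Shortest laws on boxes}

\begin{lem}\label{lem:tail}
Every non-solvable admissible group has a non-solvable tail $G$, with a box $\mathcal B=\prod a_iK$ and a cyclically reduced word $w\neq1$ vanishing on $\mathcal B$, such that:
\begin{enumerate}
\item no shorter non-trivial word vanishes on a box of $G$;
\item every non-trivial subgroup of $G$ with large normalizer is large.
\end{enumerate}
\end{lem}

\begin{proof}
Among all non-solvable tails and their boxes, choose $G,\mathcal B,w$ with $w$ shortest. Then $w$ is cyclically reduced and (1) holds. Discard the unused variables. Passing to a subgroup and then to a quotient, we may assume that $G$ is generated by the cosets $a_iK$ and is just non-solvable.

Let $K_1\leq K$ be large and normal in $G$, and let $K_1/S$ be a just non-solvable quotient. We show that $S$ is normal in $G$. Suppose that $T=N_G(S)\neq G$. Since $\mathcal B$ generates $G$, we may choose $a\in\mathcal B$ with $a_i\notin T$ for some $i$. Replacing $w$ by a cyclic permutation of $w^{\pm1}$, we may assume that it begins with $x_i$.

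Consider the Schreier graph on $T\backslash G$, with edges $(v,j)\colon v\to va_j$. Starting from $T$, the word $w$ spells a reduced closed path. Its first edge $e_0$ is not a loop. Choose coset representatives $g_v$ with $g_T=1$ and $g_{Ta_i}=a_i$. For $k_1,\dots,k_d\in K_1$, the element $w(k_1a_1,\dots,k_da_d)=1$ is the product along this path of the elements $t_{(v,j)}^{\pm1}$, where
$$t_{(v,j)}=\big(g_vk_jg_v^{-1}\big)\cdot\big(g_va_jg_{va_j}^{-1}\big)\in T.$$

The subgroups $S_v=g_v^{-1}Sg_v$ are distinct, and each $K_1/S_v$ is just non-solvable. So $S_{v'}$ has large image in $K_1/S_v$ whenever $v'\neq v$. Taking iterated commutators, the same holds for any finite intersection of such $S_{v'}$. Hence there is a derived term $R$ of $K_1/S$ such that the classes $g_vk_jg_v^{-1}S$, for $v$ on the path, can be prescribed independently in $R$.

Thus our path, read as a word in its edges, vanishes on a box of $T/S$ whose $e_0$-coordinate is $R$. Set that variable equal to $1$. The resulting word is shorter than $w$. It is non-trivial, because contracting an edge which is not a loop is a homotopy equivalence. As $T/S$ is a non-solvable tail, this is a contradiction.

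So $S\lhd G$, and hence $S=1$: each such $K_1$ is just non-solvable. Now let $U\neq1$ be normalized by such a $K_1$. If $U\cap K_1\neq1$, then $U$ is large. Otherwise $U$ centralizes $K_1$. Then the normal subgroup $C_G(K_1)$ is large, and $G$ is solvable, which is false. This proves (2).
\end{proof}

For $G,\mathcal B,w$ as in the lemma, put $f=\partial_1w$.

\begin{prop}\label{prop:comm}
There are a large normal subgroup $K_1\leq K$ and an integer $m$ with the following property. Let $\rho$ be a homomorphism with open kernel from $G$ to the units of a ring, such that $\rho(f(a))=0$ for all $a\in\mathcal B$. If $N\lhd G$ and $\rho(N)$ is abelian, then
$$(\rho([z,g])-1)^m=0\qquad(z\in N,\ g\in K_1).$$
\end{prop}

\begin{proof}
Write $f=\sum_{j=0}^r\pm u_j$, with prefixes $u_j$ of increasing length. Since $w$ is cyclically reduced, the words $v_j=u_0^{-1}u_j$ for $j\geq1$ are non-trivial and shorter than $w$.

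The group $G$ acts by conjugation on the commutative ring $C$ generated by $\rho(N)$. Let $a\in\mathcal B$ and $g_j=u_j(a)$. For $c,c'\in C$, the operator $\xi\mapsto(g_jc)\xi-\xi c$ sends $c'\rho(g_l)$ to $(g_jc-g_lc)c'\rho(g_l)$. Apply one such operator for each $j\geq1$ to $\rho(f(a))=0$, and then act by $g_0^{-1}$. We obtain
\begin{equation}\label{eq:product}
\prod_{j=1}^r\big(v_j(a)c_j-c_j\big)=0\qquad(c_1,\dots,c_r\in C).
\end{equation}

Suppose that the proposition fails. For every $n$ we then get such a ring $C_n$, with $z_n\in C_n$ and $b_n\in G^{(n)}$, such that $(b_nz_n-z_n)^n\neq0$. In a non-principal ultraproduct $\mathcal C$ of the $C_n$, the element $c=(b_nz_n-z_n)_n$ is not nilpotent. So it lies outside some prime ideal $\mathfrak p$. Let $H$ be the abstract subgroup of all $g\in G$ with $(g-1)\mathcal C\subseteq\mathfrak p$. By (\ref{eq:product}), for each $a\in\mathcal B$ some $v_j(a)$ lies in $H$.

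Therefore, for one $j$, the set $\{a:v_j(a)\in H\}$ is dense in a box $\mathcal B'=\prod a_i'K'\subseteq\mathcal B$. The subgroup $S$ generated by $v_j(\mathcal B')$ is normalized by $K'$. By Lemma \ref{lem:tail} it is non-trivial, hence large, hence finitely generated. By the Frattini argument, it is generated by finitely many elements $h_l\in H$.

For large $n$ we have $b_n\in S$, and $G$ acts on $C_n$ through a finite continuous quotient. Thus $b_nz_n-z_n\in\sum_l(h_l-1)C_n$. It follows that $c\in\mathfrak p$, a contradiction.
\end{proof}

\subsection{Groups with finite solvable quotients}

\begin{prop}\label{prop:fab}
An admissible group all of whose solvable quotients are finite is finite.
\end{prop}

\begin{proof}
Otherwise, pass to a tail $G$ as in Lemma \ref{lem:tail}. Large subgroups are now open, and $G$ is just infinite. By Fact \ref{fact}(1), $G$ is not linear. We will contradict this. Let $\Delta$ be the augmentation ideal of $\Fp[[G]]$.

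\emph{Step 1: an algebra.} Consider the image of $\Fp[[G]]$ acting on all the modules $N/N^pN'$, where $N\leq K$ is open and normal in $G$. Suppose that it is finite. Then some $\Delta^c$ kills $G_{[n]}/G_{[2n]}$ for all large $n$. So the ordinary Lie subalgebra of $\bigoplus G_{[n]}/G_{[n+1]}$ generated in degree one is finite-dimensional. The whole algebra then lives in degrees $ip^j$ with $i$ bounded, and $G$ is linear by Fact \ref{fact}(3).

Thus the image is infinite. Let $A$ be a just infinite quotient of it, let $\omega$ be the image of $\Delta$, and put $\alpha_n=\dim A/\omega^n$. By (\ref{eq:fox}), $f$ vanishes in $A$ on $\mathcal B$, and the Fox derivatives of a law of $G$ vanish in $A$ on all tuples from $G$.

Among the non-zero elements $h\in\Fp[F_d]$, with $d$ arbitrary, which vanish in $A$ on $G^d$, choose one whose Magnus expansion $h(1+X_1,\dots,1+X_d)$ has minimal order $\mu$. Since $A$ is augmented, $\mu\geq1$.

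The graded algebra $\bigoplus\omega^n/\omega^{n+1}$ has a weak identity. To see this, choose a non-zero component of the expansion, of multidegree $(\mu_i)$ with $\sum\mu_i=\mu$. Replace each $x_i$ by a product of $\mu_i$ new variables, and take the alternating sum over all ways of setting some of them equal to $1$. Every monomial in the expansion of the resulting identity involves all the new variables. Its lowest term is the full linearization of the chosen component, which is non-zero. So this linearization vanishes on leading terms of elements $g-1$ with $g\in G$, and these include all Lie monomials in degree-one elements. By Lemma \ref{lem:subexp}, $\alpha_n$ is subexponential.

\emph{Step 2: a bimodule.} Let $Z=1\otimes1$ generate the free profinite bimodule $A\widehat\otimes A$. For $x\in G^d$, define $d_ih(x)\in A\widehat\otimes A$ by linearity and the rules
$$d_i(x_j)=\delta_{ij}Zx_j,\qquad d_i(uv)=d_i(u)v+u\,d_i(v).$$
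Let $M$ be the quotient of $A\widehat\otimes A$ by the sub-bimodule generated by all $d_ih(x)$.

Then $M/M\omega$ is the quotient of $A$ by the left ideal generated by all $\partial_ih(x)$. This ideal is invariant under conjugation by $G$, hence two-sided. It is non-zero, because some $\partial_ih$ has order $\mu-1$. So $M/M\omega$ is finite, and $M$ is finitely generated as a right module. Using right-handed Fox derivatives, it is also finitely generated as a left module.

The formula $(aZb)*g=agZg^{-1}b$ defines a third continuous action of $G$, commuting with the other two. It descends to $M$, since
$$d_ih(x)*g=g\,d_ih(g^{-1}xg)\,g^{-1}.$$
Put $M_c=M*\Delta^c$. As $\Delta^c$ is a finitely generated left ideal, $M_c$ is again finitely generated on each side.

\emph{Step 3: every $M_c$ is infinite.} Otherwise some $M_c$ is zero, and an open normal subgroup $G_0$ centralizes $Z$. For $N\lhd G$, let $J_N$ be the ideal of $A$ generated by $N-1$. For $z\in N$, expand $h(x_1,\dots,zx_i,\dots,x_d)=0$ modulo $J_N^2$. This shows that $Z\mapsto z-1$ defines a bimodule map $M\to J_N/J_N^2$. Hence
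$$J_{[N,G_0]}\subseteq J_N^2.$$

Take $K_1$ and $m\geq2$ as in Proposition \ref{prop:comm}, shrinking $K_1$ so that $K_1\leq G_0$. Choose $j$ with $2^{j-1}>m$, and put $N=\gamma_j(K_1)$ and $J=J_{[N,K_1]}$. The subgroup $N'$ is open and lies in $\gamma_{2j}(K_1)$. So $J_{N'}\subseteq J^{2^{j-1}}\subseteq J^{m+1}$.

The group $[N,K_1]$ is generated by finitely many commutators $[z_l,g_l]$ with $z_l\in N$ and $g_l\in K_1$. Thus $J=\sum t_lA$, where $t_l=[z_l,g_l]-1$. Proposition \ref{prop:comm}, applied to $A/J_{N'}$, gives $t_l^m\in J^{m+1}$. Moreover, the $t_l$ commute modulo $J^3$. As $J^n=\sum t_{l_1}\cdots t_{l_n}A$, we get $J^n=J^{n+1}$ for large $n$, and so $J^n=0$. But $A/J$ is finite and $J$ is finitely generated. Hence $A$ is finite, a contradiction.

\emph{Step 4: some $M_c/M_{c+1}$ is finite.} This bimodule is generated by finitely many elements $Z*\theta$ with $\theta\in\Delta^c$. They are central modulo $M_{c+1}$, since $g(Z*\theta)g^{-1}=Z*(g\theta)$. So $M_c/M_{c+1}$ has a finite series whose factors are quotients of $A$ by two-sided ideals. Each factor is finite or isomorphic to $A$.

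Let $M$ have $r_0$ generators as a right module. If all $M_c/M_{c+1}$ were infinite, some $X=M/M_c$ would have a finite series with finite or free factors, at least $r_0+1$ of them being $A$. Since $\operatorname{Tor}_1^A(\Fp,A/\omega^n)=\omega^n/\omega^{n+1}$, we would get
$$r_0\alpha_n\geq\dim X/X\omega^n\geq(r_0+1)\alpha_n-O(\alpha_{n+1}-\alpha_n).$$
This is impossible, because $\liminf\alpha_{n+1}/\alpha_n=1$.

So some $M_c$ is infinite and finitely generated under each of the three actions. Let $Y$ be a just infinite quotient of it, where submodules now refer to all three actions together. Suppose that $Y$ has $r$ generators on the left and $r$ generators on the right. Let $E\subseteq\End(Y)$ be the algebra of operators given by the third action of $\Fp[[G]]$.

\emph{Step 5: $E$ is PI.} Put $n=2r^2$, and suppose that the Capelli polynomial has a non-zero value
$$e=\sum_{\pi\in S_n}\operatorname{sgn}(\pi)\,\theta_{\pi(1)}e_1\theta_{\pi(2)}\cdots e_{n-1}\theta_{\pi(n)}\qquad(\theta_j,e_j\in E).$$
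The submodule generated by $eY$ is the closure of $EeY$. It contains some $Y\omega^c$.

Let $X$ be any finite quotient of $Y$, and put $X_0=\{x\in X:x\omega^c=0\}$. Let $B\subseteq\End(X)$ be the image of the left action of $A$, so that $\dim B\geq\frac1r\dim X$. Consider the linear map
$$B^n\longrightarrow\End(X_A),\qquad(b_j)\longmapsto\sum b_j\theta_j.$$
Its target has dimension at most $r\dim X$.

Let $(b_j)$ lie in its kernel. The $b_j$ commute with $E$, and $e$ is alternating in the $\theta_j$. So substituting $\sum b_l\theta_l=0$ for $\theta_j$ gives $b_je=0$. Hence $b_j$ kills $X\omega^c$, that is, $b_jX\subseteq X_0$. The kernel therefore has dimension at most $nr\dim X_0$. Comparing dimensions,
$$\dim X_0\geq\Big(\frac1{r^2}-\frac1n\Big)\dim X=\frac1n\dim X.$$

Start from $X=Y/Y\omega^{cq}$, and replace $X$ by $X/X_0$ a total of $q-1$ times. The result is non-zero, since $Y\omega^{c(q-1)}\neq Y\omega^{cq}$ by Nakayama's Lemma. Thus $r\alpha_{cq}\geq(1-\frac1n)^{1-q}$ for all $q$, contradicting Step 1.

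\emph{Step 6: conclusion.} Suppose that $e'Ee=0$ with $e,e'\neq0$. Then $e'$ kills some $Y\omega^c$. So $\omega^c$ kills the open submodule generated by $e'Y$, which forces $Y$ to be finite. Hence $E$ is prime. By Fact \ref{fact}(2), it embeds in a matrix algebra over a field. The third action of $G$ has infinite image, because $Y$ is infinite and finitely generated under it. As $G$ is just infinite, this action is faithful. So $G$ is linear, which is the desired contradiction.
\end{proof}

\subsection{The general case}

\begin{proof}[Proof of Theorem \ref{thm:prop}]
We must show that admissible groups are solvable. If not, take $G$ as in Lemma \ref{lem:tail} and $K_1$ as in Proposition \ref{prop:comm}, and put $H=K_1'$. Each $G/G^{(t)}$ is a virtually nilpotent $p$-adic analytic group. Fix an embedding $\mathbb Q_p\subseteq\CC$, and let $\mathfrak h_t\subseteq\mathfrak k_t$ be the complexified Lie algebras of the images of $H$ and $K$. They are nilpotent. By the Campbell--Hausdorff formula, they satisfy every law of $G$.

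We first show that $H$ acts unipotently on $\mathfrak k_t$. Let $\rho$ be the representation of $G$ on a composition factor. The image of $G$ has an open normal subgroup acting unipotently on $\mathfrak k_t$, so $\rho$ has open kernel. Differentiating the identity $w=1$ along $\mathcal B$ gives $\rho(f(a))=0$ for $a\in\mathcal B$.

Let $\rho(N)$ be a maximal abelian normal subgroup of the finite $p$-group $\rho(G)$; it is its own centralizer. Unipotent complex matrices of finite order are trivial, so $\rho(K_1)$ centralizes $\rho(N)$ by Proposition \ref{prop:comm}. Thus $\rho(K_1)$ is abelian, and $\rho(H)=1$ as required.

Next we bound $\dim\mathfrak h_t/\mathfrak h_t^{(j)}$ independently of $t$. Let $H_t$ be the image of $H$ in $G/G^{(t)}$, and let $U$ be an open normal torsion-free nilpotent subgroup of $H_t$. Then $Q=H_t/U^{(j)}$ has complexified Lie algebra $\mathfrak h_t/\mathfrak h_t^{(j)}$. The Zariski closure of $\Ad Q$ is unipotent, hence connected, and so it equals that of $\Ad U$. Therefore $Q^{(j)}\leq\ker\Ad$. This kernel centralizes an open subgroup, so its derived subgroup is finite by Schur's theorem. It follows that $\dim Q\leq\dim H/H^{(j+1)}$.

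By Corollary \ref{cor:pronil}, $\varprojlim\mathfrak h_t$ is finite-dimensional. As $H$ is large, $\dim G/G^{(t)}$ is eventually constant. So for large $t$, all solvable quotients of $G^{(t)}$ are finite. By Proposition \ref{prop:fab}, $G^{(t)}$ is finite. Hence $G$ is solvable, a contradiction.
\end{proof}

\section{Applications to the growth of groups}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Free subsemigroups and uniform exponential growth lift from quotients. By Fact \ref{fact}(5), it therefore suffices to show that $\Gamma$ is virtually nilpotent if all its elementary amenable quotients are.

By Fact \ref{fact}(4), there are $b$ and $h$ for which $\Gamma$ has a separating family of finite quotients of the following kind. Each has a normal series of length $h$, whose factors are nilpotent or are direct products of groups of order at most $b$. We use induction on $h$, the case $h=0$ being trivial.

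Let $N$ be the intersection of the preimages of the bottom factors of these series. By induction, $\Gamma/N$ is virtually nilpotent. Let $N_0$ be the intersection of the kernels of all homomorphisms from $N$ to groups of order at most $b$. Then $N/N_0$ is locally finite, and $N_0$ has nilpotent image in each quotient from our family.

The group $\Gamma/N_0'$ is elementary amenable, hence virtually nilpotent. Its Fitting subgroup $\Gamma_1/N_0'$ is nilpotent, has finite index, and contains $N_0/N_0'$. By Fact \ref{fact}(7), $\Gamma_1$ has nilpotent image in each quotient from the family. So $\Gamma_1$ embeds in the product of its pro-$p$ completions.

Each $\Gamma/\Gamma_1^{(s)}$ is virtually solvable, hence virtually nilpotent. By Theorem \ref{thm:prop}, all these completions are virtually nilpotent. The dimension of the pro-$2$ completion bounds the Hirsch lengths of the nilpotent quotients of $\Gamma_1$. Thus some $\gamma_c(\Gamma_1)/\gamma_{c+1}(\Gamma_1)$ is finite. For every $p$ not dividing its order, the pro-$p$ completion is nilpotent of class less than $c$. Only finitely many primes remain, so $\Gamma_1$ is virtually nilpotent.
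\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:simple}]
Let $\Gamma$ have intermediate growth and satisfy a law $w$. Let $R$ be the intersection of its subgroups of finite index. By Theorem \ref{thm:main}, $\Gamma/R$ is virtually nilpotent, so $R\neq1$. Fact \ref{fact}(6), applied to a subgroup of finite index, shows that $R$ is finitely generated.

Suppose that $R$ has a proper subgroup of finite index. Then it has a characteristic one, $R_1$. The group $\Gamma/R_1$ is virtually polycyclic, hence residually finite, contrary to the definition of $R$. So $R$ has no non-trivial finite quotient, and $\Gamma$ is not locally graded.

Finally, $R$ has a simple quotient. This quotient is infinite and finitely generated, satisfies $w$, and grows subexponentially. By Gromov's theorem, its growth is intermediate.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ab} M. Ab\'ert, \emph{Group laws and free subgroups in topological groups}, Bull. London Math. Soc. 37 (2005).

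\bibitem{BMM} R. G. Burns, O. Macedo\'nska, Y. Medvedev, \emph{Groups satisfying semigroup laws, and nilpotent-by-Burnside varieties}, J. Algebra 195 (1997).

\bibitem{Chou} C. Chou, \emph{Elementary amenable groups}, Illinois J. Math. 24 (1980).

\bibitem{CM} Y. de Cornulier, A. Mann, \emph{Some residually finite groups satisfying laws}, in: Geometric Group Theory, Birkh\"auser, 2007.

\bibitem{DDMS} J. D. Dixon, M. du Sautoy, A. Mann, D. Segal, \emph{Analytic pro-$p$ groups}, 2nd ed., Cambridge University Press, 1999.

\bibitem{Fox} R. H. Fox, \emph{Free differential calculus I}, Ann. of Math. 57 (1953).

\bibitem{FLP} F. Fumagalli, F. Leinen, O. Puglisi, \emph{An upper bound for the nonsolvable length of a finite group in terms of its shortest law}, Proc. London Math. Soc. 125 (2022).

\bibitem{GLMZ} B. Greenfeld, P.-H. Leemann, C. G. Moreira, E. Zelmanov, \emph{Polynomial complexity, random graphs, and strict ergodicity}, arXiv preprint, November 2026.

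\bibitem{Gri} R. I. Grigorchuk, \emph{Degrees of growth of finitely generated groups and the theory of invariant means}, Izv. Akad. Nauk SSSR Ser. Mat. 48 (1984).

\bibitem{Gro} M. Gromov, \emph{Groups of polynomial growth and expanding maps}, Publ. Math. IH\'ES 53 (1981).

\bibitem{Hall} P. Hall, \emph{Some sufficient conditions for a group to be nilpotent}, Illinois J. Math. 2 (1958).

\bibitem{Jon} G. A. Jones, \emph{Varieties and simple groups}, J. Austral. Math. Soc. 17 (1974).

\bibitem{Kha} V. K. Kharchenko, \emph{Generalized identities with automorphisms}, Algebra i Logika 14 (1975).

\bibitem{LP} F. Leinen, O. Puglisi, \emph{Fitting height and lengths of laws in finite solvable groups}, preprint, arXiv:2304.04466.

\bibitem{LMR} P. Longobardi, M. Maj, A. H. Rhemtulla, \emph{Groups with no free subsemigroups}, Trans. Amer. Math. Soc. 347 (1995).

\bibitem{Mar} W. S. Martindale III, \emph{Prime rings satisfying a generalized polynomial identity}, J. Algebra 12 (1969).

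\bibitem{Mil} J. Milnor, \emph{Growth of finitely generated solvable groups}, J. Differential Geom. 2 (1968).

\bibitem{Osin} D. V. Osin, \emph{Algebraic entropy of elementary amenable groups}, Geom. Dedicata 107 (2004).

\bibitem{Pla} V. P. Platonov, \emph{Linear groups with identical relations}, Dokl. Akad. Nauk BSSR 11 (1967).

\bibitem{Pos} E. C. Posner, \emph{Prime rings satisfying a polynomial identity}, Proc. Amer. Math. Soc. 11 (1960).

\bibitem{Sha} A. Shalev, \emph{Combinatorial conditions in residually finite groups II}, J. Algebra 157 (1993).

\bibitem{SSW} L. W. Small, J. T. Stafford, R. B. Warfield, \emph{Affine algebras of Gelfand--Kirillov dimension one are PI}, Math. Proc. Cambridge Philos. Soc. 97 (1985).

\bibitem{Wil} J. S. Wilson, \emph{Two-generator conditions for residually finite groups}, Bull. London Math. Soc. 23 (1991).

\bibitem{WZ} J. S. Wilson, E. Zelmanov, \emph{Identities for Lie algebras of pro-$p$ groups}, J. Pure Appl. Algebra 81 (1992).

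\bibitem{Wolf} J. A. Wolf, \emph{Growth of finitely generated solvable groups and curvature of Riemannian manifolds}, J. Differential Geom. 2 (1968).

\bibitem{Z1} E. Zelmanov, \emph{Solution of the restricted Burnside problem for groups of odd exponent}, Izv. Akad. Nauk SSSR Ser. Mat. 54 (1990); \emph{for $2$-groups}, Mat. Sb. 182 (1991).

\bibitem{Z2} E. Zelmanov, \emph{Lie algebras and torsion groups with identity}, J. Comb. Algebra 1 (2017).

\end{thebibliography}

\end{document}
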